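\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=2pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\dev}{\operatorname{dev}}
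\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Diff}{\operatorname{Diff}}

\title[Foliations and symplectomorphisms of nilmanifolds]
{Pseudoholomorphic foliations and symplectomorphisms of
four-dimensional nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every almost complex structure tamed by an invariant
symplectic form on a compact four-dimensional nilmanifold admits a
foliation by pseudoholomorphic cylinders and tori. No smallness or
genericity is assumed. We deduce that every symplectomorphism of such
a nilmanifold is smoothly isotopic to an affine map. In particular, a
symplectomorphism of a linear four-torus which acts trivially on
homology is smoothly isotopic to the identity. The foliation theorem,
and the smooth triviality of symplectomorphisms homotopic to the
identity, hold for all closed aspherical symplectic four-manifolds
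with a free symplectic circle action.
\end{abstract}
\maketitle

\section{Introduction}

Compact nilmanifolds with invariant symplectic forms are among the
basic examples of symplectic geometry. They include the linear tori
and Thurston's non-K\"ahler four-manifold \cite{Thurston}, and many
questions about them reduce to questions about Lie algebras
\cite{BG}, \cite{Nomizu}. Zheng \cite{Zheng} makes this reduction for
the nilmanifolds associated with acyclic quivers, and determines which
of them are symplectic, which forms have Lagrangian fibrations coming
from normal subgroups, and what the Lefschetz ranks are. It is natural
to ask how far the algebraic data control objects which are not
invariant. We study two such objects in dimension four, namely
symplectomorphisms and pseudoholomorphic curves.

McDuff and Salamon ask whether a symplectomorphism of a torus which
acts trivially on homology is isotopic to the identity
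\cite[p.~328]{MSintro}; see also Hajduk and Tralle \cite{HT}. On $T^4$
the question is substantial even for smooth isotopies, because the
diffeomorphisms homotopic to the identity form infinitely many isotopy
classes. Lou and Zhang \cite{LZ} show that a non-trivial mapping class
of an embedded $D^4$ or $S^1\times D^3$ cannot be realized by a
symplectomorphism of $T^4$. Their argument uses the support of the
diffeomorphism, and does not apply to an arbitrary symplectomorphism.

For rational and ruled surfaces, such questions are answered by the
foliations by holomorphic spheres due to Gromov \cite{Gromov} and
McDuff \cite{McDuff}. A nilmanifold contains no holomorphic spheres.
Moser \cite{Moser} constructs foliations of tori by pseudoholomorphic
lines of Diophantine slope, for almost complex structures close to a
constant one. For an arbitrary tame structure on a linear torus,
Bangert \cite{Bangert} obtains one entire curve. Nguyen \cite{Nguyen}
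extends this to the Kodaira--Thurston manifold, and \cite{Brody}
treats invariant forms on all nilmanifolds. Our first result gives a
foliation for every tame structure in dimension four.

Let $(M,\omega)$ be a closed connected aspherical symplectic
four-manifold with a free symplectic action of $S^1=\R/\Z$, and let
$\gamma\in\pi_1(M)$ be the class of an orbit. Every four-dimensional
compact nilmanifold $\Gamma\backslash G$ with an invariant symplectic
form is of this kind, and $\gamma$ may be any primitive element of the
center of $\Gamma$. Other examples are $\Sigma\times T^2$ and
$N\times S^1$ with their usual forms, where $\Sigma$ is a surface of
positive genus and $N$ is an aspherical fibered three-manifold.

\begin{maintheorem}[Theorem~\ref{thm:existence}]\label{thm:A}
For every smooth $\omega$-tame almost complex structure $J$, there is
a continuous action of $\R\times S^1$ on $M$ whose orbit maps are
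$J$-holomorphic immersions. The circle factor acts freely, with orbits
in the class $\gamma$. The orbits of $\R\times S^1$ form a $C^1$
foliation of $M$ by $J$-holomorphic cylinders and tori.
\end{maintheorem}

We do not construct this foliation canonically. However, it comes with
a circle fibration in a definite smooth isotopy class, and this is
enough to control symplectomorphisms.

\begin{maintheorem}[Theorem~\ref{thm:isotopy}]\label{thm:B}
Every symplectomorphism of $(M,\omega)$ which is homotopic to the
identity is smoothly isotopic to the identity.
\end{maintheorem}

\begin{maintheorem}[Theorem~\ref{thm:nil}]\label{thm:C}
Let $M=\Gamma\backslash G$ be a compact four-dimensional nilmanifold
with an invariant symplectic form $\omega$.
\begin{enumerate}
\item Every symplectomorphism of $M$ is smoothly isotopic to a map
induced by an automorphism of $G$. The image of $\pi_0\Symp(M,\omega)$
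in $\pi_0\Diff(M)$ is isomorphic to the stabilizer of $[\omega]$ in
$\operatorname{Out}(\Gamma)$.
\item If $f$ and $g$ are homotopic diffeomorphisms of $M$, then
$f^*\omega$ and $g^*\omega$ are isotopic if and only if $f$ and $g$
are smoothly isotopic.
\end{enumerate}
\end{maintheorem}

Thus the question of McDuff and Salamon has a positive answer for
smooth isotopies of $T^4$, and the obstruction of Lou and Zhang to
isotopy of forms extends to all diffeomorphisms. We do not prove that
the isotopies in Theorem~\ref{thm:B} can be chosen symplectic.

The proof is a continuity argument. The circle action gives uniform
bounds for cylinders in the class $\gamma$, and hence compactness of
the space of foliations. Persistence is harder, since the leaves are
not compact and need not be stable. We show that stability can fail
only along finitely many attracting or repelling closed leaves. Near a
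given foliation, the space of foliations is then homeomorphic to the
moduli space of these tori. Over a generic path of almost complex
structures it is a one-manifold, which we follow from an invariant
foliation to any given $J$.

Several ideas come from earlier work. The use of winding numbers to
select leaves follows Hofer, Lizan and Sikorav \cite{HLS}, Hofer,
Wysocki and Zehnder \cite{HWZ}, and Bramham \cite{Bramham}. Linking
numbers are used to obtain dominated splittings and invariant surfaces
by Le Calvez \cite{LeCalvez}, and as Lyapunov functions for the
Cauchy--Riemann equation in \cite{BMV}. The finiteness of strongly
attracting orbits goes back to Pliss \cite{Pliss}.

The paper is organized as follows. In Section~\ref{sec:prelim}, we
prove the a priori bounds. In Section~\ref{sec:linear}, we compare the
growth of solutions of linear Cauchy--Riemann equations. In
Section~\ref{sec:near}, we study cylinders near a foliation. In
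Section~\ref{sec:persist}, we prove persistence. In
Section~\ref{sec:global}, we prove Theorem~\ref{thm:A}. In
Section~\ref{sec:symp}, we derive Theorems~\ref{thm:B}
and~\ref{thm:C}.

\section{Preliminaries and general tools}\label{sec:prelim}

We describe the invariant model and its ruled compactifications, and
establish compactness for cylinders and for foliations. For positivity
of intersections, unique continuation, the similarity principle and
transversality, see \cite{MS}.

\subsection{The circle action and the cyclic cover}
Write $\rho_t$ for the action, $V$ for its generator, and
$P_0:M\to N=M/S^1$ for the quotient. The form $\beta=\omega(\cdot,V)$
is closed, basic and nowhere zero. We call $\omega$ \emph{normalized}
if $\beta=dy$ for a fibration $y:M\to\R/\Z$ with connected fibers.
Every invariant symplectic form is a limit of positive multiples of
normalized invariant forms, obtained by making its class rational. We
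assume that $\omega$ is normalized unless stated otherwise.

Let $\Sigma$ be the fiber of $N\to\R/\Z$. For a connection form
$\theta$, the form $\sigma=\omega-\beta\wedge\theta$ is basic and
$d\sigma=\beta\wedge d\theta$. Hence the Euler class vanishes on
$\Sigma$, and we may choose $\theta$ with $\beta\wedge d\theta=0$.
Then $\sigma$ is closed. Since $M$ is aspherical, $\Sigma$ has positive
genus. Thus $\gamma$ generates a central infinite cyclic subgroup with
torsion-free quotient $\pi_1(N)$.

Let $Z_0$ be the section of $\ker\sigma$ with $\beta(Z_0)=1$ and
$\theta(Z_0)=0$. Fix an invariant compatible structure $J_0$ with
$J_0Z_0=V$. It preserves $H=\ker\beta\cap\ker\theta$. Let $W$ be the
infinite cyclic cover on which $y$ is real-valued, and let $\bar M$ be
the cover with fundamental group $\langle\gamma\rangle$.

For a large integer $T$, let $M_T$ be the symplectic cut \cite{Lerman}
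of $\{|y|\le T\}\subset W$. It is a sphere bundle over $\Sigma$, whose
fibers are the closures of the leaves of $\ker\sigma$. The two ends
become sections $\Sigma_\pm$. On unit collars of the ends we fix tame
structures which make the fibers and $\Sigma_\pm$ holomorphic, agree
with $J_0$ at the inner boundary, and are independent of $T$ up to deck
transformations. All structures on $M_T$ below agree with these
collars. For every tame $J$ on $M_T$, the $J$-spheres in the fiber
class form a smooth fibration, which depends continuously on $J$
\cite{McDuff}. Each sphere meets $\Sigma_-$ and $\Sigma_+$ exactly once.

\subsection{Holomorphic cylinders}
\begin{definition}
A \emph{$J$-cylinder} in $M$ is a solution $u:\R\times S^1\to M$ of
$\partial_su+J\partial_tu=0$ with bounded gradient, whose loops
$u(s,\cdot)$ represent $\gamma$. Let $\cM(J)$ be the space of
$J$-cylinders with the $C^\infty_{\mathrm{loc}}$ topology. The group
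$\R\times S^1$ acts on it by translation. A $J$-cylinder in $M_T$ is a
parametrized fiber sphere with its points on $\Sigma_\pm$ placed at
$s=\pm\infty$.
\end{definition}

Cylinders in $M$ are lifted to $W$ or $\bar M$ when convenient. A
family of smooth tame structures on $M$, or on the manifolds $M_T$, is
\emph{controlled} if their restrictions to unit slabs of $W$, moved to
a fixed slab by deck transformations, are $C^0$-precompact among tame
structures.

\begin{lemma}\label{lem:bounds}
For a controlled family and large $T$, the cylinders have uniformly
bounded energy on the annuli $[s,s+1]\times S^1$ and are uniformly
equicontinuous. There is $B>0$ such that each cylinder $u$ has an
increasing function $\cA$ with
\[
 |y(u(s,t))-\cA(s)|\le B,\qquad \cA'(s)\ge1/B,
\]
where the second inequality holds away from the ends of $M_T$.
\end{lemma}
\begin{proof}
For a loop $x$ in the class $\gamma$, the loop
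$t\mapsto\rho_{-t}x(t)$ is contractible. Let $q(x)$ be the area of a
disc which it bounds. In $M_T$ we take the disc in the complement of
$\Sigma_\pm$. By asphericity, $q$ is well defined. By compactness of
$M$, loops of length at most $\ell$ satisfy $|q|\le D(\ell)$ for some
function $D$. The same holds in $M_T$ when $T$ is large in terms of
$\ell$. Indeed, such a loop is far from one of the two sections, and the
complement of that section is aspherical.

Let $q(s)=q(u(s,\cdot))$ and
$E(s)=\int\omega(\partial_su,\partial_tu)\,dt$. Then
\[
 q'(s)=\int\omega(\partial_su,\partial_tu-V)\,dt
 =E(s)-\int\beta(\partial_su)\,dt\ge\tfrac12E(s)-c
\]
for a uniform constant $c$. The loop $u(s,\cdot)$ has length
$O(\sqrt{E(s)})$. Hence there is a uniform $Q$ such that $|q(s)|>Q$
implies $E(s)>2c+2$, and so $q'(s)>1$. But $q$ is bounded on $\R$. In
$M$ this follows from the gradient bound, and in $M_T$ we have $q\to0$
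at both ends. Therefore $|q|\le Q$ and $\int_s^{s+1}E\le4Q+2c$.

A bubble would have bounded area and diameter, so it would be a
non-constant holomorphic sphere in an aspherical region. Thus there are
no bubbles, and equicontinuity follows from Gromov compactness for
continuous almost complex structures \cite{IS}. Finally, let
$\cA(s)=q(s)+\int y(u(s,t))\,dt$. Then $\cA'=E$, which is bounded below
away from the ends because the loops are essential.
\end{proof}

Thus $\cM(J)$ is compact, as is $\bigcup_J\cM(J)$ over a
$C^\infty$-compact family. The lifts of its elements are proper.
Suppose that controlled structures on $M_T$ converge in
$C^0_{\mathrm{loc}}$, after deck transformations and with the ends
receding, to the lift of $J$. By \cite{IS}, cylinders through a fixed
compact set then subconverge in $C^0_{\mathrm{loc}}$ to $J$-cylinders.

\subsection{Holomorphic foliations}
\begin{definition}
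A \emph{$J$-foliation} is a closed translation-invariant set
$F\subset\cM(J)$ of immersions for which $u\mapsto u(0,0)$ is a
bijection $F\to M$. The images of its elements are its \emph{leaves}.
We give the set of foliations the Hausdorff topology.
\end{definition}

A $J$-foliation defines a continuous action of $\R\times S^1$ on $M$.
Since $\gamma$ is not a proper power, the circle acts freely. By
Lemma~\ref{lem:bounds}, the lifted action on $\bar M$ is free and
proper. Its quotient is a contractible surface, so we obtain a leaf
projection $\pi_F:\bar M\to\R^2$. For a loop $x$ in $\bar M$ disjoint
from a leaf $u$, let $\lk(x,u)$ be the winding number of $\pi_F\circ x$
around $\pi_F(u)$.

A $J$-cylinder contained in a leaf belongs to $F$, since a proper
holomorphic self-map of the cylinder preserving $\gamma$ is a
translation. Any other $J$-cylinder $v$ meets each leaf $u$ in isolated
points of positive index. Hence $\lk(v(s,\cdot),u)$ is nondecreasing in
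$s$, and it jumps at each intersection.

\begin{lemma}\label{lem:compact}
If tame structures $J_k$ converge smoothly to a tame structure $J$,
then every sequence of $J_k$-foliations has a subsequence converging to
a $J$-foliation.
\end{lemma}
\begin{proof}
Let $F\subset\cM(J)$ be a Hausdorff limit. It is invariant, and
$F\to M$ is onto. The lift of $u\in F$ to $\bar M$ is proper and
generates $\pi_1(\bar M)$, so it is not multiply covered. It is a
smooth limit of embeddings. Double points and critical points of a
simple curve force double points of nearby immersed curves
\cite[Appendix~E]{MS}, so $u$ is an embedding.

Suppose that lifts of $u,v\in F$ agree at $(0,0)$. If their images
differ, the intersection is isolated and persists. The approximating
cylinders are then translates of each other, by translations which
stay bounded by Lemma~\ref{lem:bounds}. This is a contradiction. Thus
the images agree, $v$ is a translate of $u$, and $v=u$.
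\end{proof}

\begin{lemma}\label{lem:model}
The only $J_0$-foliation is the foliation $F_0$ tangent to
$\ker\sigma$. Its holonomy preserves area.
\end{lemma}
\begin{proof}
The commuting fields $Z_0$ and $V$ define $F_0$, and $\sigma$ is an
invariant transverse area form. Let $v$ be a $J_0$-cylinder, and let
$\alpha(s)$ be the $\sigma$-area enclosed by $\pi_{F_0}\circ v(s,\cdot)$.
Then $\alpha'=\int|\partial_tv|_H^2\,dt$, where $|\cdot|_H$ is the norm
of the component in $H$. The loops have bounded length, so $\alpha$ is
bounded. The isoperimetric inequality in the universal cover of
$\Sigma$ gives $\alpha'\ge c|\alpha|$ with $c>0$. Hence $\alpha=0$, and
$v$ is tangent to $\ker\sigma$.
\end{proof}

\section{Winding numbers and growth of solutions}\label{sec:linear}

We show that solutions with larger winding number grow faster, and that
the solutions with winding number zero form a plane. Write $z=s+it$.
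For a complex function $\xi$ on $I\times S^1$, let $w_\xi(s)$ be the
winding number of $\xi(s,\cdot)$ when it is defined.

\begin{definition}
A function $\xi$ is \emph{$C$-regular} if it has no zeros and
$|\xi(z')|\le e^{C(1+|z-z'|)}|\xi(z)|$ for all $z,z'$. It is
\emph{regular} if this holds for some $C$.
\end{definition}

\begin{lemma}\label{lem:harnack}
Suppose that $\xi\not\equiv0$ and $|\dbar\xi|\le C|\xi|$ on
$I\times S^1$. The zeros of $\xi$ are isolated and have positive index,
so $w_\xi$ is nondecreasing. Moreover, the following hold with $C'$
depending only on $C$ and $c>0$.
\begin{enumerate}
\item If $I=[a,\infty)$ and $\xi=O(e^{Cs})$, then $w_\xi$ is eventually
constant. If its final value is nonnegative, then $\xi$ is $C'$-regular
for large $s$.
\item Suppose that $0<|\xi|\le1$, that $w_\xi=0$, and that $|\xi|\ge c$
on each boundary circle of $I\times S^1$. Then $\xi$ is $C'$-regular at
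distance at least one from the boundary.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion is the similarity principle. The mean
$b(s)=\int\log|\xi|\,dt$ is continuous, and
$|b'-2\pi w_\xi|\le2C$ on circles without zeros. In (i), this gives
$w_\xi\le3C/2\pi$. Thus $w_\xi$ is eventually constant, and $\xi$ has
no zeros for large $s$.

Where there are no zeros, write $\xi=\exp(2\pi w_\xi z+g)$, with $g$
single-valued and $|\dbar g|\le C$. On functions with mean zero on each
circle, $\dbar$ has an integrable fundamental solution. Hence
\[
 \log|\xi|=b(s)+\operatorname{Re}h+O(1),
\]
where $h$ is holomorphic with mean zero on each circle, and the error
depends only on $C$. The upper bound for $|\xi|$ bounds the positive
part of $\operatorname{Re}h$, and therefore its $L^1$ norm on each
circle. This bound is uniform on the boundary circles in (ii), and it
grows at most linearly at an infinite end. Fourier expansion shows that
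$\operatorname{Re}h$ is uniformly bounded in the stated range. The
bound for $b'$ completes the proof.
\end{proof}

We now consider
\begin{equation}\label{eq:linear}
 \dbar\xi+A\xi=0,
\end{equation}
where $A$ is a bounded measurable field of real-linear maps.

\begin{lemma}\label{lem:domination}
For every $C$ there is $L$ with the following property. If $|A|\le C$,
and $\xi,\zeta$ are $C$-regular solutions of \eqref{eq:linear} on
$[0,L]\times S^1$ with $w_\xi>w_\zeta$, then
\[
 \frac{|\xi(L,0)|}{|\xi(0,0)|}\ge8\,\frac{|\zeta(L,0)|}{|\zeta(0,0)|}.
\]
\end{lemma}
\begin{proof}
Let $r(s)=|\xi(s,0)/\zeta(s,0)|$. On each circle, $|\xi/\zeta|$ lies
between $r(s)/C_1$ and $C_1r(s)$, with $C_1$ depending on $C$. For real
$\lambda>0$, the solution $\xi-\lambda\zeta$ has winding $w_\xi$ at $s$
if $\lambda<r(s)/C_1$, and winding $w_\zeta$ if $\lambda>C_1r(s)$.
Since winding does not decrease, $r(s)\le C_1^2r(s')$ whenever $s<s'$.

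If the lemma fails, then $r/r(0)$ is uniformly bounded above and below
on arbitrarily long intervals. Translate to their midpoints, normalize,
and pass to a limit, with weak convergence of $A$ and locally uniform
convergence of the solutions. We obtain regular solutions on
$\R\times S^1$ with different winding numbers and bounded quotient
$\xi/\zeta$.

This quotient winds around zero, so it takes positive real values. Let
$\lambda_*$ be their supremum, and choose points $z_j$ at which the
values are real and tend to $\lambda_*$. Translate by $z_j$, divide both
solutions by $|\zeta(z_j)|$, and pass to a further limit
$(\xi',\zeta')$. The solution $\xi'-\lambda_*\zeta'$ vanishes at the
origin. It is not identically zero, because the winding numbers differ,
so this zero is isolated and has positive index. Therefore
$\xi-\lambda\zeta$ vanishes near $z_j$ for some $\lambda>\lambda_*$ and
large $j$. This is a contradiction.
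\end{proof}

\begin{lemma}\label{lem:plane}
The regular solutions of \eqref{eq:linear} on $\R\times S^1$ with
winding zero, together with $0$, form a real vector space $K$.
Evaluation at any point is an isomorphism $K\to\mathbb C$. The
regularity constant depends only on $\sup|A|$.
\end{lemma}
\begin{proof}
Replace $A$ by zero for $|s|\ge R$. We obtain an operator of index two
on the trivial bundle over the sphere. Its nonzero solutions have no
zeros, so its kernel is two-dimensional. These solutions are uniformly
regular by the proof of Lemma~\ref{lem:harnack}, in which $h=0$. As
$R\to\infty$, a subsequence of the kernels converges to a plane $K$ of
regular solutions of \eqref{eq:linear} with winding zero.

Let $\xi$ be any regular solution with winding zero, and choose
$\zeta\in K$ with $\zeta(0,0)=\xi(0,0)$. Suppose that $\eta=\xi-\zeta$
is not identically zero. Replacing $z$ by $-z$ if necessary, we may
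assume that $w_\eta>0$ for large $s$. By Lemma~\ref{lem:harnack}(i),
$\eta$ is regular there. Lemma~\ref{lem:domination} then shows that
$|\eta|/|\xi|$ and $|\eta|/|\zeta|$ both tend to infinity, which is
impossible.
\end{proof}

\section{Cylinders near a holomorphic foliation}\label{sec:near}

Fix a $J$-foliation $F$. We show that $F$ is of class $C^1$, and that
two nearby cylinders can link each other only if one of them links one
of finitely many closed leaves.

\subsection{Normal graphs and regularity}
Let $\dev(u,s)$ be the uniform distance on $[-1,1]\times S^1$ from
$u(s+\cdot,\cdot)$ to the set $F$. A $J'$-cylinder $u$ is
\emph{$\delta$-close to $F$} at time $s$ if $\dev(u,s)\le\delta$ and
$J'$ is within $\delta$ of $J$, in a fixed metric for the $C^\infty$
topology. When no time is specified, we require this for all $s$. By
compactness and unique continuation, cylinders which are
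$\delta_j$-close at time zero, with $\delta_j\to0$, subconverge in
$C^\infty_{\mathrm{loc}}$ to elements of $F$.

We work in $\bar M$. Along a cylinder $u$ close to $F$, use the normal
exponential map and a unitary normal frame with bounded connection
form. Choose its homotopy class so that the nearby leaves of $F$ have
winding zero. For $u\in F$, the winding number of a small normal
section is then the linking number of its graph with $u$. If the graph
of a $C^1$-small section $\xi$ is $J'$-holomorphic, then
\begin{equation}\label{eq:graph}
 \dbar\xi+A_u\xi=O(|\xi|^2+|\xi||\nabla\xi|),
\end{equation}
where $\dbar+A_u$ is the linearized normal operator \cite{HLS}. The
coefficients are uniformly bounded, so $|\dbar\xi|\le C|\xi|$. For
$u\in F$, let $K_u$ be the plane given by Lemma~\ref{lem:plane} for
$A_u$. By uniqueness and the uniform regularity constant, it depends
continuously on $u$.

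\begin{lemma}\label{lem:graphs}
There is $r\in(0,1)$ such that for each $\eps\in(0,r)$ there is
$\delta>0$ with the following property. Let $u,v$ be $J'$-cylinders
which are $\delta$-close to $F$ at times $s,s'$. Suppose that $v(s',t')$
lies in the normal disc of radius $r$ at $u(s,t)$. Then $v$ is locally
the graph of a section $\xi$ over $[s-1,s+1]\times S^1$ which satisfies
\eqref{eq:graph}.
\begin{enumerate}
\item If $|\xi(s,t)|\le\delta$, then the graph extends over
$[s-1/\eps,s+1/\eps]\times S^1$, with $C^1$ norm at most $\eps$.
\item If $|\xi(s,t)|\ge\eps$, then $|\xi|\ge\delta$ on
$\{s\}\times S^1$ and $w_\xi(s)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The lifted leaves of $F$ are pairwise disjoint proper embeddings, and
they form a compact family modulo deck transformations. This gives $r$
and proves the assertions for $u,v\in F$. The general case follows by
letting $\delta$ tend to zero and passing to a limit.
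\end{proof}

Apply Lemma~\ref{lem:harnack} on a maximal interval where
$|\xi|<r/2$, using Lemma~\ref{lem:graphs}(ii) at its finite ends. We
obtain a constant $C'$, depending only on $F$, such that the following
sections are $C'$-regular in their interiors, once the cylinders are
sufficiently close to $F$: those with no zeros and winding zero, and,
for large $s$, those which stay small with positive winding. If the
cylinders are close to $F$ only on a half-line, the first statement
also holds for all sufficiently large $s$.

\begin{lemma}\label{lem:rescale}
Let $J_j\to J$, and let $J_j$-cylinders $u_j$ converge to $u\in F$. Let
$\xi_j$ be sections along $u_j$ with $J_j$-holomorphic graphs, which are
$C'$-regular on annuli exhausting $\R\times S^1$ and satisfy
$\xi_j(0,0)\to0$. Then a subsequence of $\xi_j/|\xi_j(0,0)|$ converges
to a $C'$-regular solution of $\dbar\xi+A_u\xi=0$. If the winding
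numbers are zero, the limit belongs to $K_u$.
\end{lemma}
\begin{proof}
Regularity and \eqref{eq:graph} give local $W^{1,p}$ bounds for the
rescaled sections, and the rescaled right-hand side tends to zero. The
last assertion is Lemma~\ref{lem:plane}.
\end{proof}

\begin{proposition}\label{prop:C1}
The foliation $F$ is of class $C^1$. If $J_j\to J$ and $J_j$-foliations
$F_j$ converge to $F$, then their local projections to a fixed smooth
transversal converge in $C^1$.
\end{proposition}
\begin{proof}
Two distinct nearby leaves of $F$ or $F_j$ differ by a section without
zeros. Its winding is zero, because we can move one leaf away through
leaves until Lemma~\ref{lem:graphs}(ii) applies. By
Lemma~\ref{lem:rescale}, the difference quotients of the leaves at $u$
converge, uniformly in $u$. The derivative in a normal direction is the
unique element of $K_u$ with that initial value. The planes $K_u$ depend
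continuously on the cylinder and on the almost complex structure. This
gives $C^1$ foliation charts and their convergence.
\end{proof}

\subsection{Attracting leaves and linking}
Choose $L$ by Lemma~\ref{lem:domination}, for a constant exceeding
$C'$, the bound for $A_u$, and the regularity constant of $K_u$. For
$u\in F$, let
\[
 m(u)=\max_{0\ne\zeta\in K_u}\frac{|\zeta(L,0)|}{|\zeta(0,0)|}.
\]
Extend $m$ to a positive continuous function on the cylinders near $F$.
Lemmas~\ref{lem:domination} and~\ref{lem:rescale} give the following
estimates, whenever $u$ is sufficiently close to $F$, $|\xi(0,0)|$ is
sufficiently small, and $\xi$ is $C'$-regular on a sufficiently long
annulus centered at zero:
\begin{align}
 |\xi(L,0)|&\le\tfrac{11}{10}\,m(u)\,|\xi(0,0)|&&\text{if }w_\xi=0,
 \label{eq:slow}\\
 |\xi(L,0)|&\ge4\,m(u)\,|\xi(0,0)|&&\text{if }w_\xi>0.\label{eq:fast}
\end{align}

A closed leaf is an embedded torus, and it carries a unique invariant
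probability measure. Let $\cT^+$ be the set of closed leaves on which
$\log m$ has mean at most $-\log2$.

\begin{lemma}\label{lem:attractors}
Along each leaf in $\cT^+$, the elements of $K_u$ decay exponentially as
$s\to\infty$. Every invariant probability measure $\mu$ on $F$ with
$\int\log m\,d\mu\le-\log2$ gives positive mass to a leaf in $\cT^+$.
The set $\cT^+$ is finite.
\end{lemma}
\begin{proof}
Let $\nu$ be an ergodic invariant measure with
$\int\log m\,d\nu\le-\log2$, and let $\tau$ be translation by $(L,0)$.
By Birkhoff's theorem, there are a constant $c$ and a set of positive
measure on which
\[
 \prod_{j<n}m(\tau^ju)\le c\,(3/5)^n\qquad\text{for all }n.
\]
Take a $\tau$-recurrent point $u$ in this set. By \eqref{eq:slow}, all
leaves through a small transversal disc at $u(0,0)$ converge
exponentially to $u$. At a late and close return of $u$, the holonomy
maps this disc into itself. A fixed point gives a closed leaf $Y$ to
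which $u$ is asymptotic, and recurrence implies that $u$ parametrizes
$Y$. The displayed inequality and regularity give exponential decay of
$K_u$. In particular, $Y$ attracts a neighborhood of itself.

There are at most countably many attracting leaves. Hence $\nu$ is
carried by one of them, which belongs to $\cT^+$. This proves the first
assertion, and the second follows by ergodic decomposition. If $\cT^+$
were infinite, a limit of the measures of distinct leaves would give
positive mass to some $Y\in\cT^+$. Other closed leaves would then enter
the basin of $Y$, which is impossible.
\end{proof}

Define $\cT^-$ in the same way after replacing $z$ by $-z$, and let
$\cT=\cT^+\cup\cT^-$.

\begin{definition}
A cylinder $v$ in $\bar M$ is \emph{unlinked with $\cT$} if, for every
lift $\bar Y$ of a leaf in $\cT$, either $v$ parametrizes $\bar Y$, or
$v$ is disjoint from $\bar Y$ and $\lk(v(s,\cdot),\bar Y)=0$.
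\end{definition}

When the leaves in $\cT$ are holomorphic for the structures considered,
this property passes to limits by positivity of intersections.

\begin{proposition}\label{prop:nolink}
There is $\delta_0>0$ with the following property. Suppose that the
leaves in $\cT$ are $J'$-holomorphic. Let $u,v$ be $J'$-cylinders which
are unlinked with $\cT$ and $\delta_0$-close to $F$ at all times
$s\ge0$. Then no part of $v$ with $s\ge1$ is a graph of positive winding
over a circle of $u$ with $s\ge1$. The corresponding assertion holds for
negative times and negative winding.
\end{proposition}
\begin{proof}
Otherwise there are counterexamples $u_j,v_j$ with $\delta_j\to0$. Let
$\xi_j$ be the section with positive winding. Its winding cannot
decrease while the graph exists. By Lemma~\ref{lem:graphs}(ii), the
graph therefore continues for all later $s$, and $\sup|\xi_j|\to0$.
Thus, for large $j$, inequality \eqref{eq:fast} applies to all
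sufficiently late translates of $(u_j,\xi_j)$.

Take logarithms and average over $[s_j,S]\times S^1$, where $s_j$ is
large and $S\to\infty$. Since $\xi_j$ is bounded, a weak limit $\mu_j$
of the corresponding averages of translates of $u_j$ satisfies
$\int\log m\,d\mu_j\le-\log4$. A weak limit of the $\mu_j$ is an
invariant measure on $F$ with the same property. By
Lemma~\ref{lem:attractors}, it gives positive mass to some
$Y\in\cT^+$. Hence, along a subsequence, $u_j$ comes within $o(1)$ of
$Y$ at arbitrarily large times.

Fix a large $j$ and a late such visit, and let $\bar Y$ be the nearby
lift. If $u_j$ parametrizes $\bar Y$, then $v_j$ links $\bar Y$,
contrary to the hypothesis. Otherwise $\bar Y$ is the graph over $u_j$
of a small regular section $\eta_j$ with winding zero. The planes $K_u$
decay exponentially along $Y$. By Lemma~\ref{lem:rescale}, there is
consequently a fixed time over which $|\eta_j|$ is halved, as long as it
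is small. Thus $\eta_j$ exists and stays small for all later $s$.

Now \eqref{eq:slow} and \eqref{eq:fast} give
$|\xi_j|/|\eta_j|\to\infty$ as $s\to\infty$. Hence $\xi_j-\eta_j$ has
positive winding for large $s$. This winding number is the linking
number of $v_j$ with $\bar Y$, a contradiction. The assertion for
negative times follows by replacing $z$ by $-z$.
\end{proof}

\section{Persistence of holomorphic foliations}\label{sec:persist}

We first attach a deformation class to each foliation. For foliations
in the class of $F_0$, we then obtain nearby foliations as limits of
spheres in $M_T$.

\subsection{Suspension structures}
\begin{definition}
A \emph{suspension structure} is a triple $(P,\eta,Z)$. Here $P:M\to X$
is an oriented $C^1$ circle fibration over a closed three-manifold,
$\eta:X\to\R/\Z$ is a $C^1$ map, and $Z$ is a continuous vector field
on $X$ with $d\eta(Z)>0$. We require $\omega$ to be positive on the
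planes $dP^{-1}(\R Z)$, oriented by $Z$ followed by the fiber. Two
triples are \emph{equivalent} if they are related by paths of such
triples and by diffeomorphisms of the base.
\end{definition}

For fixed $X$, these conditions are open in the
$C^1\times C^1\times C^0$ topology. Hence nearby triples are
equivalent, and paths can be approximated by smooth paths of smooth
triples. The model foliation gives the triple $(P_0,y,Z_0)$.

Let $F$ be a $J$-foliation. A smooth map $\eta:M\to\R/\Z$ homotopic to
$y$ is \emph{adapted} to $F$ if $\partial_s(\eta\circ u)>0$ for every
$u\in F$. The functions $\cA$ of Lemma~\ref{lem:bounds} define a
continuous map $M\to\R/\Z$ with this property and with continuous
leafwise derivative. Smoothing it in the charts of
Proposition~\ref{prop:C1} gives an adapted map.

On each lifted leaf, the level sets of an adapted map are circles, since
they are graphs over the $t$-circle. They form a $C^1$ circle fibration
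of $\bar M$, which descends to $M$ because $\gamma$ is not a proper
power. Both $\eta$ and the direction of the leaves descend to its base.
We obtain a suspension structure whose planes are tangent to $F$.

\begin{lemma}\label{lem:class}
The equivalence class of this suspension structure depends only on $F$,
and it is locally constant in $(J,F)$.
\end{lemma}
\begin{proof}
The adapted maps form a convex set, and a map adapted to $F$ is adapted
to all nearby foliations. By Proposition~\ref{prop:C1}, a small change
of $F$, or a $C^1$-small change of $\eta$, changes the local projections
along the circles by a $C^1$-small amount. The new circle fibration is
then given by a map to the same base which is $C^1$-close to $P$. It is
obtained by taking the center of mass of $P$ over each new circle. The
induced $\eta$ and $Z$ are also close, so the triples are equivalent.
\end{proof}

We call $F$ \emph{standard} if its class is that of $(P_0,y,Z_0)$.

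\subsection{Construction of nearby foliations}
We use the notation $\cT$ and $\delta_0$ of Section~\ref{sec:near},
decreasing $\delta_0$ so that Lemma~\ref{lem:graphs} applies.

\begin{proposition}\label{prop:persist}
Let $F$ be a standard $J$-foliation, and let $0<\delta\le\delta_0$. If
$J'$ is sufficiently close to $J$ and the leaves in $\cT$ are
$J'$-holomorphic, then there is exactly one $J'$-foliation which is
$\delta$-close to $F$ and contains these leaves.
\end{proposition}
\begin{proof}
Let $\cG(J')$ be the set of $J'$-cylinders which are $\delta$-close to
$F$ and unlinked with $\cT$. It is closed and translation-invariant, it
consists of immersions, and it contains the leaves in $\cT$. Every
foliation as in the statement is contained in $\cG(J')$. Indeed, each of
its other leaves can be moved far from a given lift $\bar Y$ through
leaves disjoint from $\bar Y$. It therefore suffices to show that
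evaluation $\cG(J')\to M$ is bijective.

\emph{Injectivity.} Suppose that $u,v\in\cG(J')$ agree at $(0,0)$. Then
$v$ is a graph over $u$ of a section $\xi$ with a zero. If
$\xi\not\equiv0$, its winding is positive just after this zero or
negative just before it. Both cases contradict
Proposition~\ref{prop:nolink}. Thus $\xi\equiv0$. Continuing the graph
in both directions gives $u=v\circ g$ for a holomorphic covering $g$ of
the cylinder. It preserves $\gamma$ and fixes the origin, so $g$ is the
identity.

\emph{Reference fibrations.} Fix a path of suspension structures
$(P_\lambda,\eta_\lambda,Z_\lambda)$ over $N$, with $0\le\lambda\le1$,
from $(P_0,y,Z_0)$ to a structure representing $F$. Fix also a
continuous path of tame structures from $J_0$ to $J$ which preserve the
corresponding planes.

Given $n$, approximate the first path by a smooth one, with error at
most $1/n$. We may arrange that the leaves in $\cT$ are leaves of the
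last smooth structure. Indeed, they are attracting or repelling, so a
sufficiently good approximation has closed leaves $C^1$-close to them,
and a $C^1$-small isotopy corrects the difference. By Ehresmann's
theorem, we may assume that $\eta_\lambda=y$ and
$P_\lambda=P_0\circ\psi_\lambda^{-1}$ for a smooth isotopy
$\psi_\lambda$ starting at the identity.

Choose a function $\lambda(y)$ which equals one for $|y|\le3n$, varies
very slowly, and vanishes near $|y|=T$, where $T$ is large. Lift the
isotopy to $W$. Then $x\mapsto\psi_{\lambda(y(x))}(x)$ is a
diffeomorphism. Apply it to the foliation spanned by $V$ and a lift of
$Z_{\lambda(y)}$. The tangent planes of the result are everywhere close
to planes of the fixed path, and the result equals $F_0$ near the ends.
We thus obtain a fibration $\pi^\sharp:M_T\to\Sigma$ by symplectic
spheres.

Choose a smooth tame structure $J^\sharp$ which makes these spheres
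holomorphic and is $C^0$-close to the fixed path of almost complex
structures. These structures form a controlled family. On
$\{|y|\le2n\}$, the lifts of the leaves in $\cT$ lie in fibers of
$\pi^\sharp$. On the same region, $J^\sharp$ and the fibers approach $J$
and $F$ in $C^0$ as $n\to\infty$.

For $-1\le R\le n$, let $J_R$ equal $J'$ on $\{|y|\le R\}$ and
$J^\sharp$ on $\{|y|\ge R+1\}$. In between, take $D(-D^2)^{-1/2}$, where
$D$ is a convex combination of $J'$ and $J^\sharp$ given by a fixed
cutoff function of $|y|-R$. For $J'$ close to $J$ and $n$ large, this is
a continuous controlled family with $J_{-1}=J^\sharp$. The fibers of
$\pi^\sharp$ which contain lifts of $\cT$ are $J_R$-holomorphic for
every $R$.

\emph{Surjectivity.} Suppose that $J'_j\to J$ and that no element of
$\cG(J'_j)$ passes through $p_j$. Lift the points $p_j$ to a fixed
compact subset of $W$. For given $j$ and $n$, let $v_R$ be the
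$J_R$-cylinder in $M_T$ with $v_R(0,0)=p_j$. It depends continuously on
$R$. Consider the interval
\[
 I_R=\{s\mid|\cA(s)|\le R+B'\},
\]
where $\cA$ belongs to $v_R$. We take the constant $B'$ so large that
$0\in I_R$ and all loops at times outside the interior of $I_R$ lie in
$\{|y|>R+1\}$.

The sphere $v_R$ has two further properties. Lift $\pi^\sharp\circ v_R$
to the universal cover $\R^2$ of $\Sigma$. First, $v_R$ is disjoint from
or equal to each fiber containing a lift of $\cT$, since both are
$J_R$-spheres in the fiber class. In the disjoint case its loops have
winding zero around the corresponding points of $\R^2$. Second, the
part of $v_R$ before $I_R$ is a $J^\sharp$-holomorphic disc. By
positivity of intersections, the loops before $I_R$ have nonnegative
winding around every point of $\R^2$ which they avoid. Similarly, the
loops after $I_R$ have nonpositive winding.

These winding numbers are intersection numbers of a fiber with a
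compact annulus joining the loop to a circle in another fiber. They
therefore converge to linking numbers with the leaves of $F$ in the
limits taken below. In particular, each limit is unlinked with $\cT$.

Let $\Delta(R)=\max_{s\in I_R}\dev(v_R,s)$, which is continuous in $R$.
Fix a large $j$. If $\Delta(n)<\delta$ for infinitely many $n$, then the
cylinders $v_n$ subconverge to an element of $\cG(J'_j)$ through $p_j$.
This is excluded. We may therefore choose $n_j\ge j$ and a least value
$R_j\in[-1,n_j]$ with $\Delta(R_j)\ge\delta$. Either $R_j=-1$ or
$\Delta(R_j)=\delta$.

Translate a time realizing $\Delta(R_j)$ to zero, apply deck
transformations, and let $j\to\infty$. The almost complex structures
converge to $J$ in $C^0_{\mathrm{loc}}$. A subsequence of the cylinders
converges to a $J$-cylinder $v$, and the translated intervals converge
to a closed interval $I$. We have the following properties.
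\begin{enumerate}
\item $\dev(v,0)\ge\delta$, so $v\notin F$.
\item If $I$ is unbounded, then $v$ is $\delta$-close to $F$ on $I$.
\item The linking numbers of $v$ with the leaves of $F$ are nonnegative
before a finite left end of $I$, and nonpositive after a finite right
end.
\end{enumerate}
Choose a time $s_0\in I$, at distance greater than two from any finite
end if $I$ is unbounded. Let $u$ be the leaf of $F$ through $v(s_0,0)$.
By (i), the nondecreasing function $\lk(v(s,\cdot),u)$ jumps at $s_0$.
Thus it is positive just after $s_0$ or negative just before $s_0$. In
the first case, (iii) shows that $I$ has no right end. By (ii), $v$ is
then $\delta$-close to $F$ for all later times, and it is a graph of
positive winding over $u$. This contradicts
Proposition~\ref{prop:nolink}. The second case is symmetric.
\end{proof}

\section{Existence of holomorphic foliations}\label{sec:global}

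We now follow the model foliation along a generic path. The following
theorem, together with Proposition~\ref{prop:C1}, proves
Theorem~\ref{thm:A}. Indeed, any tame structure is also tamed by a
nearby multiple of a normalized form.

\begin{theorem}\label{thm:existence}
Every $\omega$-tame structure $J_1$ admits a standard $J_1$-foliation.
\end{theorem}
\begin{proof}
Join $J_0$ to $J_1$ by a path $J_\lambda$ of tame structures. A finite
disjoint union of embedded holomorphic tori with trivial normal bundles
is a simple curve of index zero. By the transversality theorem for
simple curves \cite[Chapter~3]{MS}, we may choose the path so that the
parametrized moduli spaces of all such unions are one-manifolds over
$0<\lambda<1$.

Let $\cX$ be the space of pairs $(\lambda,F)$, where $F$ is a standard
$J_\lambda$-foliation. It is compact by Lemmas~\ref{lem:compact}
and~\ref{lem:class}. Fix $(\lambda_0,F)\in\cX$ with $\lambda_0<1$, and
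let $Y_1,\dots,Y_k$ be the leaves in the corresponding set $\cT$. Their
normal bundles are trivial, since each has a flat connection with
trivial holonomy along $\gamma$. Let $\mathcal U$ be the space of tuples
$(\lambda,Y'_1,\dots,Y'_k)$, where $\lambda$ is near $\lambda_0$ and
$Y'_i$ is a $J_\lambda$-holomorphic torus smoothly close to $Y_i$. We
claim that $\cX$ and $\mathcal U$ are locally homeomorphic at the given
points.

For each $Y_i$, an iterate of the forward or backward holonomy is a
contraction of a small transversal disc. By Proposition~\ref{prop:C1},
the same holds for every nearby foliation $F'$. Thus $F'$ has a unique
closed leaf $Y'_i$ near $Y_i$, and this leaf depends continuously on
$F'$. This defines a continuous map from a neighborhood in $\cX$ to
$\mathcal U$.

Conversely, given a nearby point of $\mathcal U$, choose a
diffeomorphism $\kappa$ close to the identity with $\kappa(Y'_i)=Y_i$
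for all $i$. Apply Proposition~\ref{prop:persist} to
$\kappa_*J_\lambda$ and pull back by $\kappa$. We obtain a unique
$J_\lambda$-foliation near $F$ which contains the tori $Y'_i$. It is
standard by Lemma~\ref{lem:class}. Since $\delta$ in
Proposition~\ref{prop:persist} is arbitrary, these foliations converge
to $F$ as the point of $\mathcal U$ converges to the given one. By
Lemma~\ref{lem:compact}, a small neighborhood in $\cX$ may be taken
compact. The continuous injection above is therefore a local
homeomorphism, as claimed.

It follows that $\cX$ is a one-manifold over $0<\lambda<1$. By
Lemma~\ref{lem:model}, there is exactly one point over $\lambda=0$. Its
set $\cT$ is empty, because the holonomy preserves area. Hence $\cX$ is
a half-open interval near this point, and its part over $[0,1)$ is a
one-manifold with exactly one boundary point. This manifold cannot be
compact. Since $\cX$ is compact, it contains a point with $\lambda=1$.
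\end{proof}

\section{Symplectomorphisms and further consequences}\label{sec:symp}

We apply Theorem~\ref{thm:existence} to the image of $J_0$ under a
symplectomorphism. This reduces the smooth isotopy problem to the
quotient three-manifold. In this section $\omega$ need not be
normalized.

\begin{theorem}\label{thm:isotopy}
Let $(M,\omega)$ be a closed connected aspherical symplectic
four-manifold with a free symplectic circle action. Every
symplectomorphism $\varphi$ homotopic to the identity is smoothly
isotopic to the identity.
\end{theorem}
\begin{proof}
Choose a multiple $\omega'$ of a normalized form very close to $\omega$.
The forms $\omega'$ and $\varphi^*\omega'$ are cohomologous and close to
each other. By Moser's argument, $\varphi$ is smoothly isotopic to a
symplectomorphism of $\omega'$. We may therefore assume that $\omega$
is normalized.

The structure $\varphi_*J_0$ is tame. Since $\varphi$ preserves
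$\gamma$, Lemma~\ref{lem:model} shows that $\varphi_*F_0$ is the only
$\varphi_*J_0$-foliation. By Theorem~\ref{thm:existence}, it is
standard. The map $y\circ\varphi^{-1}$ is adapted to it, and the
associated circle fibration is $P_0\circ\varphi^{-1}$. Hence this
fibration is joined to $P_0$ by a path of circle fibrations, up to a
diffeomorphism of $N$. We smooth the path and apply Ehresmann's theorem.
After a smooth isotopy, $\varphi$ then preserves the oriented fibration
$P_0$.

The induced diffeomorphism of $N$ acts on $\pi_1(N)$ by an inner
automorphism. The manifold $N$ is Haken, because it fibers over the
circle with fiber of positive genus. For a closed orientable Haken
manifold, the diffeomorphism group is homotopy equivalent to the space
of self-homotopy equivalences \cite{Waldhausen}, \cite{Hatcher76},
\cite{Hatcher83}. Thus the induced map is isotopic to the identity. Lift
this isotopy using a connection. Since $\Diff^+(S^1)$ retracts
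equivariantly to the rotations, we may now assume that
$\varphi(x)=\rho_{g(P_0x)}(x)$ for a smooth map $g:N\to S^1$.

This map acts on $\pi_1(M)$ by $a\mapsto a\gamma^{c(a)}$, where
$c\in H^1(N;\Z)$ is the class of $g$. Since $\varphi$ is homotopic to
the identity, this automorphism is conjugation by an element whose
image in $\pi_1(N)$ is central. By the same theorem on Haken manifolds,
every central element is the trace of a loop in $\Diff(N)$. Lifting such
a loop gives an isotopy from the identity to a fiberwise rotation which
induces the same conjugation. After composing $\varphi$ with the inverse
of this rotation, we have $c=0$. Then $g$ is null-homotopic, and
$\varphi$ is smoothly isotopic to the identity.
\end{proof}

Let $M=\Gamma\backslash G$ be a compact nilmanifold with a symplectic
form induced by a left-invariant form on $G$. The center of $\Gamma$ is
a lattice in the center of $G$ \cite{Malcev}. For a primitive central
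element $\gamma$, translation by $\exp(t\log\gamma)$ is a free
symplectic circle action. Thus Theorems~\ref{thm:existence}
and~\ref{thm:isotopy} apply whenever $\dim M=4$. This includes the two
four-dimensional quotients of positive path Lie groups in \cite{Zheng},
which are $T^4$ and the Kodaira--Thurston manifold.

\begin{theorem}\label{thm:nil}
Let $M=\Gamma\backslash G$ have dimension four, and let $\omega$ be an
invariant symplectic form.
\begin{enumerate}
\item Every symplectomorphism is smoothly isotopic to a map induced by
an automorphism of $G$. The action on $\pi_1$ identifies the image of
$\pi_0\Symp(M,\omega)$ in $\pi_0\Diff(M)$ with the stabilizer of
$[\omega]$ in $\operatorname{Out}(\Gamma)$.
\item For homotopic diffeomorphisms $f$ and $g$, the forms $f^*\omega$
and $g^*\omega$ are joined by a path of cohomologous symplectic forms
if and only if $f$ and $g$ are smoothly isotopic.
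\end{enumerate}
\end{theorem}
\begin{proof}
Every automorphism of $\Gamma$ extends to $G$ \cite{Malcev}, and so
induces a diffeomorphism $\alpha$ of $M$. Suppose that $\alpha$
preserves $[\omega]$. The forms
$(1-\lambda)\omega+\lambda\alpha^*\omega$ are invariant and
cohomologous. Their squares are invariant four-forms with the same
nonzero integral, so they are all symplectic. By Moser's argument,
$\alpha$ is smoothly isotopic to a symplectomorphism $\varphi_\alpha$.
Since $M$ is aspherical, every symplectomorphism $\varphi$ is homotopic
to such a map $\alpha$. Theorem~\ref{thm:isotopy}, applied to
$\varphi\circ\varphi_\alpha^{-1}$, proves (i).

If $f^*\omega$ and $g^*\omega$ are joined by a path of cohomologous
symplectic forms, Moser's argument shows that $f\circ g^{-1}$ is
smoothly isotopic to a symplectomorphism. This symplectomorphism is
homotopic to the identity, so Theorem~\ref{thm:isotopy} shows that $f$
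and $g$ are smoothly isotopic. The converse follows by pulling back
$\omega$ along an isotopy.
\end{proof}

\end{document}
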